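\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bR}{\mathbf{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cinf}{C^\infty}
\newcommand{\rdu}{\bR^{2|1}}
\newcommand{\la}{\langle}
\newcommand{\rb}{\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newcommand{\TMF}{\mathrm{TMF}}
\newcommand{\MF}{\mathrm{MF}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

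\begin{document}
\title{String Structures and Parallel Transport along Supersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a parallel transport along $2|1$-dimensional supercylinders in a manifold $X$ from a string structure and a positive energy representation of a loop group. If the character of the representation is modular, the transport extends to a $2|1$-dimensional Euclidean field theory over $X$, defined on the whole bordism category of Stolz and Teichner. It follows that, for $X$ closed, the Chern character of every class in $\TMF^0(X)$ is that of a field theory, after multiplication by an integer depending only on $\dim X$. We also find a field theory over $S^{24}$ whose Chern character does not come from $\TMF$. Thus locality cannot be omitted from the Stolz--Teichner conjecture.
\end{abstract}
\maketitle

\section{Introduction}

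Stolz and Teichner, following an idea of Segal \cite{Se}, conjecture that Euclidean field theories of dimension $2|1$ over a manifold $X$ are cocycles for the cohomology theory $\TMF$ of topological modular forms \cite[Conjecture 1.17]{ST2}. One obstacle is a lack of examples. In dimension $1|1$, examples come from Dumitrescu's parallel transport along superpaths \cite{Du}. They account for all of K-theory, and their partition functions give the Chern character \cite{Ha}. In dimension $2|1$, theories over a point are described in \cite[Theorem 1.15]{ST2}. Over a manifold, a theory of free fermions was outlined in \cite{ST1}, and Berwick-Evans \cite{BE2} constructs it on cylinders and tori whose maps to $X$ are constant up to nilpotents. As far as we know, no such theory has been defined on all bordisms over $X$. Here we construct theories defined on all bordisms, and enough of them to account for $\TMF^0(X)$ rationally.

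In Dumitrescu's construction a vector bundle with connection is pulled back to a superpath, and one solves $\nabla_D\psi=0$, where $D$ is an odd square root of the time derivative. On a $2|1$-dimensional supersurface the square of $D$ is $\partial_{\bar z}$ instead. The operator $\nabla_D$ and its square then define a connection that is flat in every direction annihilated by $dz$.

We use this to transport loops. Let $P\to X$ be a principal $G$-bundle with a connection and a string structure, and let $\sH$ be a positive energy representation of the loop group of $G$. As a loop moves through a supercylinder in $X$, a vector of $\sH$ evolves by an equation of the form
\[
\partial_t\psi=\big(2\pi i\,\dot\tau L_0-J(\alpha)+\text{scalar}\big)\psi .
\]
Here $\tau$ is the position of the loop, $L_0$ is the energy, $J$ is the action of the loop algebra, and $\alpha$ is the component of the connection in a direction annihilated by $dz$. The scalar comes from the string structure. It cancels the central term in the commutators of $J$, so that the result does not depend on the way the loop moves. If the character of $\sH$ is modular, the trace of the transport around a supertorus does not depend on where the torus is cut. This gives the main result (Theorem \ref{main}):
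\begin{quote}
\emph{A string structure on $P$ and a real positive energy representation with modular character determine a $2|1$-dimensional Euclidean field theory over $X$. Its Chern character is $\sum_nq^n\ch(P\times_G\sH_n)$, where $\sH_n$ is the subspace of energy $n$.}
\end{quote}
No vertex algebra structure on $\sH$ is needed. This leaves enough freedom to prescribe the Chern character (Theorem \ref{realize}):
\begin{quote}
\emph{For each $d$ there is a positive integer $N_d$ with the following property. If $X$ is a closed $d$-manifold and $\xi\in\TMF^0(X)$, then $N_d\ch(\xi)$ is the Chern character of a field theory over $X$.}
\end{quote}
The Chern character is a concordance invariant, so this is the existence half of the conjecture over $\bQ$, for the field theories defined in \cite{ST2}. Berwick-Evans \cite{BE1} had proved the corresponding statement over $\bC$ for functions on the space of nearly constant supertori, without extending them to field theories.

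We end with an example (Corollary \ref{sphere}): \emph{there is a field theory over $S^{24}$ with Chern character $2\Delta\cdot[S^{24}]$, and no class in $\TMF^0(S^{24})$ has this Chern character.} The conjecture is stated for \emph{local} theories, whose definition is not yet settled, and Stolz and Teichner expected this restriction to be necessary. The example proves that it is, already in degree zero. All our theories have degree zero. We do not extend them down to points, and we do not address torsion classes or the injectivity half of the conjecture.

Several ingredients are known. The passage from loop group representations to modular characteristic classes is due to Brylinski \cite{Br1}, Liu \cite{Li} and Ando \cite{An}. The physical model is the fibered current algebra of \cite{DS}, and the identities of Section \ref{modular} are the Ward identities of the WZW model \cite{Ga2}. Traces of loop group elements are related to bundles on elliptic curves in \cite{EFK}. Bunk and Waldorf \cite{BW} construct smooth field theories, without supersymmetry, from gerbes. Closest to Section \ref{transport} is the work of Dai and Han \cite{DH}, who use positive energy representations to define an elliptic holonomy and elliptic Bismut--Chern characters on the double loop space. The trace in Section \ref{modular} is a version of their holonomy for supertori.

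\section{A short review of supersurfaces}

We use supermanifolds with complex structure sheaves, as in \cite{DM,ST2}. Everything comes in families over a supermanifold $S$, and forms and vector fields on a family are taken along the fibers. All constructions are natural in $S$, so we shrink $S$ whenever convenient.

\subsection{Euclidean supersurfaces}
An $S$-point of $\rdu$ is a triple $(z,\bar z,\theta)$ of functions on $S$. Here $\theta$ is odd, and $z,\bar z$ are even with complex conjugate reductions. The Euclidean group $\rdu\rtimes Spin(2)$ is generated by the translations and the rotations
\begin{equation}\label{iso}
(z+\ell,\ \bar z+\bar\ell+\theta\theta_0,\ \theta+\theta_0),\qquad (u^2z,\ u^{-2}\bar z,\ u^{-1}\theta).
\end{equation}
A \emph{supersurface} is a family $\Sigma\to S$ with charts in $S\times\rdu$ whose transition maps are $S$-points of this group. Its reduction is a family of flat spin surfaces. The vector fields
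\[
\partial_z,\qquad \partial_{\bar z},\qquad D=\partial_\theta+\theta\partial_{\bar z}
\]
are preserved by translations and rescaled by rotations, and $D^2=\partial_{\bar z}$. We write $dz,\omega,d\theta$ for the dual coframe. It satisfies $d\omega=\pm(d\theta)^2$.

\subsection{Connections and three-forms}
The next two lemmas are familiar in superspace geometry (compare \cite{RSV}).

\begin{lem}\label{conn}
Let $A$ be a connection with curvature $F$ on a principal bundle over $\Sigma$. Then $\mu=\frac12F(D,D)\,\omega$ is globally defined, and the curvature of $\tilde A=A+\mu$ is a multiple of $dz$.
\end{lem}
\begin{proof}
A rotation rescales $F(D,D)$ and $\omega$ by inverse factors. The covariant derivatives of $\tilde A$ satisfy $\tilde\nabla_D=\nabla_D$ and $\tilde\nabla_{\bar z}=\nabla_D^2$. Hence $[\tilde\nabla_D,\tilde\nabla_D]=2\tilde\nabla_{\bar z}$ and $[\tilde\nabla_D,\tilde\nabla_{\bar z}]=0$. So the curvature vanishes on the span of $D$ and $\partial_{\bar z}$, which is the kernel of $dz$.
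\end{proof}

If $A$ is pulled back from an ordinary manifold, then $F(D,D)$ is nilpotent, so $A$ and $\tilde A$ have the same reduction.

\begin{lem}\label{three}
A closed $3$-form on $\Sigma$ is equal to $d\beta$ for a unique $\beta\in\omega\wedge\Omega^1$.
\end{lem}
\begin{proof}
Modulo $\omega$ we have $d(\omega\wedge\chi)=\pm(d\theta)^2\chi$. For $p\geq3$ the module $\omega\wedge\Omega^{p-2}$ has basis $\omega(d\theta)^{p-2}$, $\omega(d\theta)^{p-3}dz$. The module $\Omega^p/\omega\wedge\Omega^{p-1}$ has basis $(d\theta)^p$, $(d\theta)^{p-1}dz$. So $d$ induces an isomorphism from the first to the second. Given a closed $3$-form $K$, the case $p=3$ gives a unique $\beta$ with $K-d\beta\in\omega\wedge\Omega^2$. This difference is closed, so it vanishes by the case $p=4$.
\end{proof}

\subsection{Horizontal loops}\label{loops}
A \emph{strip} in $\Sigma$ is a family of compact flat cylinders with geodesic boundary in the reduction of $\Sigma$. Its width is allowed to be zero.

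Suppose that $\Sigma$ is a neighborhood of a strip, or a family of tori. Develop its universal cover into $S\times\rdu$. A nontrivial deck transformation reduces to a translation of the plane. It therefore acts by $z\mapsto(1+\varepsilon)z+\ell$, with $\varepsilon$ nilpotent and $\ell$ invertible. Since deck transformations commute, $\kappa=\varepsilon/\ell$ is the same for all of them. The form $dz/(1+\kappa z)$ is then invariant, and changing the developing map multiplies it by an invertible function on $S$.

Given a primitive deck transformation $\gamma$, let $\varpi$ be the multiple of this form with period $1$ along $\gamma$, and write $\varpi=d\zeta$ on the universal cover. We can use $(\zeta,\bar z,\theta)$ as coordinates. By \eqref{iso}, \emph{the deck transformations are affine in these coordinates}, and they change $\zeta$ by constants.

Let $I=[0,1]$, and let $x$ be the coordinate on $S^1=\bR/\bZ$. A map $\iota:S\times I^k\times S^1\to\Sigma$ over $S$, with reduced image in the strip or torus, is \emph{horizontal} if
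\[
\zeta\circ\iota=x+\tau
\]
on the universal cover, for an even function $\tau$ on $S\times I^k$. For $k=0$ we call $\iota$ a \emph{horizontal loop}, and for $k=1$ a \emph{path}. The imaginary part of the reduction of $\tau$ is the \emph{height}. A path is \emph{monotone} if its height is nondecreasing.

\begin{lem}\label{horizontal}
Horizontal loops exist at every height, and convex combinations of lifts of horizontal maps are lifts of horizontal maps. If $\Sigma$ is a torus and $\gamma_1=\gamma,\gamma_2$ is a basis of deck transformations, there is a map $\iota:S\times\bR^2/\bZ^2\to\Sigma$ inducing this basis, with $\iota^*\varpi=dx+\tau dy$ for a function $\tau$ on $S$.
\end{lem}
\begin{proof}
The second claim holds because $\gamma$ is affine. For the first, take any map $c_0:S\times\bR\to\rdu$ with $\zeta\circ c_0=x+\tau$. Take a compactly supported $\rho\geq0$ with $\sum_n\rho(x-n)=1$. Then $c(x)=\sum_n\rho(x-n)\gamma^nc_0(x-n)$ satisfies $\zeta\circ c=x+\tau$ and $c(x+1)=\gamma c(x)$. For a torus, average over $\bZ^2$ in the same way.
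\end{proof}

\subsection{Field theories and their Chern character}\label{eft}
We recall the definition of \cite[\S\S2, 4]{ST2}. An \emph{object} over $X$ is the germ of a supersurface $Y\to S$, with a map to $X$, along a compact core that reduces to a union of closed geodesics. One side of each component is labelled as its past. We write $Y^\vee$ for $Y$ with the sides exchanged. A \emph{bordism} is a supersurface with a map to $X$ and a compact core, whose boundary is identified with a source and a target. The identifications are isometries over $X$ on one side of each boundary circle, and hence to infinite order along it.

By the Gauss--Bonnet theorem, a connected bordism is locally in $S$ of one of four types:
\begin{itemize}
\item[(I)] a strip from $Y_0$ to $Y_1$;
\item[(L)] a strip from $Y_0\sqcup Y_1^\vee$ to $\emptyset$;
\item[(R)] a strip of everywhere positive width from $\emptyset$ to $Y_1\sqcup Y_0^\vee$;
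\item[(T)] a torus.
\end{itemize}
A \emph{$2|1$-dimensional Euclidean field theory} $E$ over $X$ assigns to each object a sheaf $E(Y)$ of complete locally convex $\bZ/2$-graded $\cinf(S)$-modules, and to each bordism a continuous module map. The assignment must be natural for base change and isometries. It must take gluing to composition, and disjoint unions to completed projective tensor products. Finally, it must take the flip of $Y$, which is the parity automorphism of its total space, to the grading involution. From now on we say simply \emph{field theory}.

For $\tau$ in the upper half plane $\bH$, put $q=e^{2\pi i\tau}$. Consider the family $\Pi TX\times\rdu/(\bZ+\tau\bZ)$, mapped to $X$ by $g\mapsto g+\theta\,dg$ on functions. The value of $E$ on it is a function on $\Pi TX$, that is, a form $Z_\tau=\sum_jZ_\tau^{2j}$ on $X$. Invariance under odd translations shows that this form is closed \cite{Ha,BE1}. The \emph{Chern character} of $E$ is
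\[
\ch(E)=\sum_j(4\pi\im\tau)^{-j}\,[Z^{2j}_\tau].
\]
It is natural in $X$, and is therefore a concordance invariant.

The \emph{direct sum} of two theories is defined by adding their values on connected objects and bordisms. It adds Chern characters. We also use the Arf theory, the invertible topological theory of spin surfaces with partition function $(-1)^{\mathrm{Arf}}$ (see \cite{Gu}). It assigns an odd line to the periodic circle and an even line to the antiperiodic one, and the spin flip acts by the parity. Applied to reductions of supersurfaces, it is a field theory with Chern character $-1$. Tensoring with it changes the sign of $\ch$. So \emph{the Chern characters of field theories over $X$ form a group}.

\section{String structures and their parallel transport}\label{transport}

In this section we construct the transport along supercylinders and study its traces.

\subsection{Setup}\label{setup}
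Let $G$ be a compact, connected, simply connected Lie group, with Lie algebra $\fg$ and Cartan subalgebra $\ft$. Fix a positive integer level for each simple factor, and let $b$ be the corresponding invariant bilinear form on $\fg_\bC$. For $SU(n)$ at level $k$ it is $b(\xi,\eta)=k\operatorname{tr}\xi\eta$. Put $\la\ ,\ \rb=b/4\pi i$.

Let $P\to X$ be a principal $G$-bundle with connection $A$ and curvature $F$. The Chern--Simons form
\[
CS(A)=\la A,dA\rb+\tfrac13\la A,[A,A]\rb
\]
on $P$ satisfies $d\,CS(A)=\la F,F\rb$. The level determines a class $p(P)\in H^4(X;\bZ)$ represented by $\la F,F\rb/2\pi i$. At level one it is $-c_2$ for $SU(n)$ and $\frac12p_1$ for $Spin(n)$.

A \emph{string structure} on $(P,A)$ is a gerbe with connection on $P$ whose curvature is
\[
C=CS(A)-H
\]
for a $3$-form $H$ on $X$. Curvatures are normalized to have periods in $2\pi i\bZ$. A string structure exists if $p(P)=0$ (see \cite{Re,Wa}). Indeed, for $X$ connected the sequence $H^3(X)\to H^3(P)\to H^3(G)\to H^4(X)$ is exact with integer or real coefficients, so $H$ can be chosen to make $C$ closed with periods in $2\pi i\bZ$.

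We need three standard properties of the transgression of a gerbe \cite{Ga1}, \cite[Chapter 6]{Br2}. The local formulas for transgression only evaluate and integrate pulled back forms, so they apply when the parameter space $S'$ is a supermanifold.
\begin{itemize}
\item[(G1)] A map $c:S'\times S^1\to P$ determines a line bundle $\sL_c$ with connection over $S'$, naturally in $S'$. Its curvature is $R(v,w)=\int c^*C(v,w,\partial_x)\,dx$. It is canonically trivial if $c$ does not depend on $x$.
\item[(G2)] If $c^\vee(x)=c(-x)$, then $\sL_{c^\vee}$ is dual to $\sL_c$ as a bundle with connection. The pairing is symmetric in $c$ and $c^\vee$.
\item[(G3)] For a map $S\times S^1\times S^1\to P$, the holonomy of $\sL$ around the second circle is unchanged by the action of $SL_2(\bZ)$ on the torus. It equals $1$ if the map factors through a circle.
\end{itemize}

A \emph{positive energy representation} of level $b$ is a Hilbert space $\sH=\bigoplus_{n\in\bZ}\sH_n$ with a unitary action of the affine algebra \cite{PS,Ka}. We require that $L_0$ acts on $\sH_n$ by $n$, and that $\Tr q^{L_0}<\infty$ for $0<q<1$. A smooth loop $\xi:S^1\to\fg_\bC$ acts by an operator $J(\xi)$, which is skew-symmetric if $\xi$ takes values in $\fg$. Letting the loop $e^{-2\pi inx}\xi_n$ lower the energy by $n$, we have
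\begin{equation}\label{comm}
[J(\xi),J(\eta)]=J([\xi,\eta])+2\int\la\xi,\eta'\rb\,dx,\qquad [2\pi iL_0,J(\xi)]=J(\xi').
\end{equation}
Choose $n_0$ with $L=L_0+n_0\geq1$. Put $\|v\|_r=\|L^rv\|$, and let $\sH^\infty$ be the Fr\'echet space defined by these norms. The representation is an orthogonal sum of irreducible ones, which fall into finitely many types. So the energy bounds of Goodman and Wallach \cite[\S3]{GW} apply: for each real $r$ there are $C$ and $k$ with
\begin{equation}\label{energy}
\|J(\xi)v\|_r\leq C\|\xi\|_{C^k}\|v\|_{r+1/2}.
\end{equation}

We call $\sH$ \emph{real} if it has an antiunitary involution that commutes with $L_0$ and conjugates $J(\xi)$ to $J(\xi^\vee)$ for $\fg$-valued $\xi$. This gives a symmetric bilinear form with
\begin{equation}\label{pairing}
(L_0v,w)=(v,L_0w),\qquad (J(\xi)v,w)=-(v,J(\xi^\vee)w).
\end{equation}
An irreducible representation is real if its lowest energy space is a real representation of $G$. For any $\sH$, let $\bar\sH$ be the conjugate space, on which $\fg$-valued $\xi$ acts by $J(\xi^\vee)$. It has the same level, and $\sH\oplus\bar\sH$ is real.

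Let $\sK$ be the Fr\'echet space of operators $U$ such that $L^rUL^r$ is of trace class for all $r$. For real $\sH$, the bilinear form identifies $\sK$ with $\sH^\infty\hat\otimes\sH^\infty$. Indeed, the projective tensor product of two Hilbert spaces is a space of trace class operators, and $\hat\otimes$ commutes with the inverse limit over $r$.

The \emph{character} of $\sH$ is $f(\tau,h)=\Tr\big(q^{L_0}e^{2\pi iJ(h)}\big)$, for $h\in\ft_\bC$. It is invariant under $\tau\mapsto\tau+1$. We call it \emph{modular} if also
\begin{equation}\label{jacobi}
f(-1/\tau,h/\tau)=e^{\pi i\,b(h,h)/\tau}f(\tau,h).
\end{equation}

\subsection{The evolution equation}
\begin{lem}\label{ode}
Let $\Lambda(t)=2\pi i\,\dot\tau(t)L_0-J(\alpha(t))$, where $\dot\tau$ is an even function on $S\times I$ and $\alpha$ is an even $\fg_\bC$-valued function on $S\times I\times S^1$. Suppose that the reductions satisfy
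\[
\sigma:=\im\dot\tau\geq0,\qquad \alpha=\xi+\sigma\eta,
\]
with $\xi$ smooth and $\fg$-valued, and $\eta$ smooth and $\fg_\bC$-valued.
\begin{enumerate}
\item The equation $\partial_t\psi=\Lambda\psi$ has a unique smooth solution for each initial value in $\cinf(S;\sH^\infty)$. The map $U:\psi(0)\mapsto\psi(1)$ is continuous and $\cinf(S)$-linear.
\item If $\dot\tau=\tau$ is independent of $t$ and $\sigma>0$, then $U\in\cinf(S;\sK)$. More precisely, $U$ is obtained by substitution from a holomorphic map $\bH\times\cinf(I\times S^1;\fg_\bC)\to\sK$, $(\tau,\alpha)\mapsto U(\tau,\alpha)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose first that $S$ is an ordinary manifold, and let $r\geq0$ be an integer. By \eqref{comm}, $[L^r,J(\xi)]$ is a combination of the operators $J(\xi^{(j)})L^{r-j}$ with $j\geq1$. Since $J(\xi)$ is skew, \eqref{energy} gives $|\re\la J(\xi)v,v\rb_r|\leq C\|v\|_r^2$, where $\la\ ,\ \rb_r$ is the inner product of $\|\ \|_r$. Hence
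\[
\re\la\Lambda v,v\rb_r\leq-2\pi\sigma\|v\|_{r+1/2}^2+C\sigma\|v\|_{r+1/2}\|v\|_r+C\|v\|_r^2\leq C'\|v\|_r^2,
\]
locally uniformly in $S$. This gives uniqueness.

The same estimate holds for the compressions of $\Lambda$ to $\bigoplus_{n\leq m}\sH_n$. The solutions of the compressed equations are therefore bounded in every norm, as are their time derivatives. Since $L^{-1}$ is compact, a subsequence converges to a solution. The resulting propagators $U(t,t')$ are bounded for each norm $\|\ \|_r$.

The derivatives of $\Lambda$ along $S$ lose at most one power of $L$. So Duhamel's formula
\[
U_s-U_{s'}=\int_0^1U_s(1,t)(\Lambda_s-\Lambda_{s'})U_{s'}(t,0)\,dt
\]
shows inductively that the solution is smooth in $s\in S$. For general $S$, expand in the odd coordinates. The equation becomes a finite triangular system with the reduced operator on the diagonal, and Duhamel's formula solves it.

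(2) Put $e_t=e^{2\pi it\tau L_0}$. The $n$-th term of the Dyson series for $U$ is, up to sign, the integral over the simplex $t_0+\dots+t_n=1$ of
\[
e_{t_0}J_1e_{t_1}\cdots J_ne_{t_n},
\]
where each $J_j$ is a value of $J(\alpha)$. Multiply this on both sides by $L^r$. Move both powers of $L$ to the factor with the largest $t_j$, conjugating the operators $J_j$ on the way. Then write each $e_{t_j}$ as $e_{t_j/3}^3$.

By \eqref{energy}, one third absorbs the adjacent $L^{\pm r}J_jL^{\mp r}$, at a cost $Ct_j^{-1/2}$. A second third has norm $(\Tr|e_{1/3}|)^{t_j}$ in the Schatten class of exponent $1/t_j$. The last third of the longest factor absorbs $L^{2r}$, at a cost $C(n+1)^{2r}$. The remaining factors have bounded product. By H\"older's inequality, the trace norm of the $n$-th term is at most
\[
C^{n+1}(n+1)^{2r}\,\Tr|e_{1/3}|\int\prod_{j\geq1}t_j^{-1/2}
=C^{n+1}(n+1)^{2r}\,\Tr|e_{1/3}|\,\frac{\pi^{n/2}}{\Gamma(n/2+1)}.
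\]
So the series converges in $\sK$, locally uniformly in $(\tau,\alpha)$. Its terms are holomorphic. It solves the equation, so its sum is $U$. Nilpotent parts of $\tau$ and $\alpha$ are substituted by Taylor's formula.
\end{proof}

\subsection{A flat connection on loops}
Fix a string structure on $(P,A)$ and a map $\phi:\Sigma\to X$ from a supersurface. Pull everything back along $\phi$, and form $\tilde A=A+\mu$ as in Lemma \ref{conn}. The string structure can be corrected accordingly.

\begin{lem}\label{B}
There is a natural $2$-form $B$ on $\phi^*P$ with $C+dB=CS(\tilde A)$.
\end{lem}
\begin{proof}
Let $F_t$ be the curvature of $A+t\mu$. The transgression formula reads
\[
CS(\tilde A)-CS(A)=T+d\la\mu,A\rb,\qquad T=2\int_0^1\la\mu,F_t\rb\,dt,
\]
and $T$ is a form on $\Sigma$. Since $dH=\la F,F\rb$, we get $d(H+T)=\la F_1,F_1\rb$. This vanishes, because $F_1$ is a multiple of $dz$. Write $H+T=d\beta$ as in Lemma \ref{three}, and put $B=\beta+\la\mu,A\rb$.
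\end{proof}

A \emph{frame} for a horizontal map is a lift to $\phi^*P$. Since $\pi_0G=\pi_1G=\pi_2G=0$, frames exist for $k\leq2$, and a frame given over the boundary of $I^k$ extends over $I^k$. This is obstruction theory for the reduced map. The nilpotent part of a frame is then extended by a partition of unity.

Let $\iota$ be a framed horizontal map. Put $a=\iota^*\tilde A$ and $a_x=a(\partial_x)$. For a coordinate $t$ on $I^k$, put
\[
V_t=\partial_t-(\partial_t\tau)\partial_x,\qquad \alpha_t=a(V_t),\qquad m_t=\int\la a_x,\alpha_t\rb\,dx .
\]
Define a connection on $\sL_\iota\otimes\sH^\infty$ in the directions of $I^k$ by
\begin{equation}\label{nabla}
\nabla_t=\nabla^{\sL}_t+\int\iota^*B(\partial_t,\partial_x)\,dx+m_t-2\pi i(\partial_t\tau)L_0+J(\alpha_t).
\end{equation}

\begin{prop}\label{flat}
The connection \eqref{nabla} is flat.
\end{prop}
\begin{proof}
Take two coordinates $s,t$. The vector fields $V_s,V_t,\partial_x$ commute, and $\iota^*\varpi$ annihilates $V_s$ and $V_t$. The curvature of $\tilde A$ is a multiple of $\varpi$, so
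\begin{equation}\label{zero}
V_s\alpha_t-V_t\alpha_s+[\alpha_s,\alpha_t]=0 .
\end{equation}
By \eqref{comm} and \eqref{zero}, the last two terms of \eqref{nabla} contribute only the scalar $2\int\la\alpha_s,\alpha_t'\rb dx$ to $[\nabla_s,\nabla_t]$. The term $m$ contributes $\partial_sm_t-\partial_tm_s$. By (G1) and Lemma \ref{B}, the first two terms contribute the integral over $x$ of
\begin{align*}
CS(a)(V_s,V_t,\partial_x)
&=\la\alpha_s,V_ta_x-\alpha_t'\rb+\la\alpha_t,\alpha_s'-V_sa_x\rb\\
&\qquad+\la a_x,V_s\alpha_t-V_t\alpha_s\rb+2\la a_x,[\alpha_s,\alpha_t]\rb\\
&=V_t\la a_x,\alpha_s\rb-V_s\la a_x,\alpha_t\rb-\la\alpha_s,\alpha_t'\rb+\la\alpha_t,\alpha_s'\rb .
\end{align*}
The second equality uses \eqref{zero}. The integral is $\partial_tm_s-\partial_sm_t-2\int\la\alpha_s,\alpha_t'\rb dx$, which cancels the other two contributions.
\end{proof}

\subsection{Parallel transport along supercylinders}
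For a framed horizontal loop $c$, put $\sE(c)=\sL_c\otimes\cinf(S;\sH^\infty)$. Let $c_0,c_1$ be two such loops in a strip, with $c_1$ nowhere lower than $c_0$. By Lemma \ref{horizontal} they are joined by a monotone path, which we frame.

Along this path the reduction of $a$ is $\fg$-valued, and $\alpha_t=a(\partial_t)-(\partial_t\tau)a_x$. So Lemma \ref{ode} applies to the equation $\nabla_t\psi=0$, the scalar terms being harmless. Solving it gives a continuous $\cinf(S)$-linear map
\[
SP(c_1,c_0):\sE(c_0)\to\sE(c_1).
\]
The reversed loop $c^\vee$ is horizontal for the generator $\gamma^{-1}$, which reverses heights. For real $\sH$, (G2) and \eqref{pairing} give a symmetric pairing of $\sE(c)$ with $\sE(c^\vee)$.

\begin{thm}\label{sp}
The maps $SP$ have the following properties.
\begin{enumerate}
\item $SP(c_1,c_0)$ does not depend on the framed path. It is natural for base change and isometries, and depends only on the infinite jet of $(\Sigma,\phi)$ along the strip between the two loops.
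\item (Gluing) $SP(c,c)=1$ and $SP(c_2,c_1)\,SP(c_1,c_0)=SP(c_2,c_0)$.
\item (Reversal) If $\sH$ is real, then $SP(c_0^\vee,c_1^\vee)$ is the transpose of $SP(c_1,c_0)$.
\item (Trace class) If $c_1$ is everywhere higher than $c_0$, then $SP(c_1,c_0)$ is a smooth family in $\sK$.
\end{enumerate}
\end{thm}

\noindent\textbf{Proof of (1).} Reparametrizing a path does not change the transport, so we may take paths to be constant near their ends.

Suppose first that two paths have lifts to the universal cover with the same endpoints. Their convex combinations form a square with coordinates $(s,t)$, monotone in $t$. Extend the frame from its boundary. Let $\psi$ solve $\nabla_t\psi=0$ with $\psi(s,0)=v$. By Proposition \ref{flat}, $\nabla_s\psi$ solves the same equation with initial value $0$, so it vanishes. At $t=1$ we have $\nabla_s=\partial_s$. Hence $\psi(s,1)$ does not depend on $s$.

In general the endpoints of the lifts differ by a power of $\gamma$. It therefore remains to check that the path $\iota(t,x)=c_1(x+t)$ has trivial transport. It factors through a circle, so $\alpha_t=0$ and $\iota^*B=0$, and the holonomy of $\sL$ is $1$ by (G3). The transport is thus $e^{2\pi iL_0}=1$.

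The forms $\varpi$, $\tilde A$ and $B$ are natural. We only pull them back along maps with reduced image in the strip, and such pullbacks depend only on infinite jets along it. \qed

\medskip\noindent\textbf{Proof of (2).} Use the constant path, and the concatenation of two paths. \qed

\medskip\noindent\textbf{Proof of (3).} Replacing $\iota(t,x)$ by $\iota(t,-x)$ replaces $\sL$ by its dual and $\alpha_t$ by $\alpha_t^\vee$. It changes the signs of $\tau$, of $m_t$ and of the term involving $B$. By \eqref{pairing}, the result is the connection dual to \eqref{nabla}. So the pairing of two parallel sections is constant in $t$. \qed

\medskip\noindent\textbf{Proof of (4).} Along the straight path $\partial_t\tau$ is independent of $t$, so Lemma \ref{ode}(2) applies. \qed

\subsection{Invariance under modular transformations}\label{modular}
Let $\tau\in\bH$, and let $a=a_xdx+a_ydy$ be a $\fg_\bC$-valued $1$-form on $\bR^2/\bZ^2$. Put $\alpha=a_y-\tau a_x$ and
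\[
\sZ(\tau,a)=\exp\Big(-\iint\la a_x,\alpha\rb\,dx\,dy\Big)\,\Tr U(\tau,\alpha),
\]
where $y$ is the time variable in Lemma \ref{ode}. This is a holomorphic function of $(\tau,a)$. A change of coordinates in $SL_2(\bZ)$ replaces $(\tau,a)$ by a pair $(\tau',a')$. Here $a'$ is the same form written in the new coordinates, and $dx'+\tau'dy'$ is proportional to $dx+\tau dy$.

\begin{prop}\label{ward}
If the character of $\sH$ is modular, then $\sZ(\tau',a')=\sZ(\tau,a)$.
\end{prop}

\begin{proof}
We first establish three properties of $\sZ$ that do not refer to the coordinates. Let $\xi$ be a $\fg_\bC$-valued function on the torus.

(i) \emph{The derivative of $\sZ$ in the direction $\delta=\xi\,(dx+\tau dy)$ is $-\big(\int\la\delta\wedge a\rb\big)\sZ$.} Indeed, $\alpha$ does not vary, and $a_x$ varies by $\xi$.

(ii) \emph{The derivative of $\sZ$ in the direction $d\xi+[a,\xi]$ is $\big(\int\la d\xi\wedge a\rb\big)\sZ$.} To see this, put $V=\partial_y-\tau\partial_x$ and $\nabla=\partial_y-2\pi i\tau L_0+J(\alpha)$. The variation of $\alpha$ is $V\xi+[\alpha,\xi]$. By \eqref{comm},
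\[
J(V\xi+[\alpha,\xi])=[\nabla,J(\xi)]-2\int\la\alpha,\partial_x\xi\rb\,dx .
\]
In Duhamel's formula the commutator integrates to a boundary term. With $\xi_0=\xi|_{y=0}$, the variation of $U$ is
\[
UJ(\xi_0)-J(\xi_0)U+2\Big(\iint\la\alpha,\partial_x\xi\rb\Big)U .
\]
The commutator has trace zero, since $U\in\sK$. The variation of $\iint\la a_x,\alpha\rb$ is $\iint\la\partial_x\xi,\alpha\rb+\la a_x,V\xi\rb$. So the derivative of $\sZ$ is $\sZ$ times
\[
\iint\la\partial_x\xi,\alpha\rb-\la V\xi,a_x\rb=\iint\la\partial_x\xi,a_y\rb-\la\partial_y\xi,a_x\rb=\int\la d\xi\wedge a\rb .
\]

(iii) \emph{The proposition holds if $a$ is constant and $\ft_\bC$-valued.} Write $a=2\pi i(u\,dx+v\,dy)$ and $h=\tau u-v$. Then
\[
\sZ(\tau,a)=e^{\pi i\,b(u,h)}f(\tau,h).
\]
The two generators of $SL_2(\bZ)$ replace $(\tau,u,v)$ by $(\tau+1,u,u+v)$ and by $(-1/\tau,v,-u)$. The first fixes $u$ and $h$. The second replaces $h$ by $h/\tau$, and by \eqref{jacobi} it gives
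\[
e^{\pi i\,b(v+h,h)/\tau}f(\tau,h)=e^{\pi i\,b(u,h)}f(\tau,h).
\]

Now fix $\tau$, and let $\mathcal D(a)=\sZ(\tau',a')-\sZ(\tau,a)$. It satisfies the linear equations (i) and (ii), and it vanishes on the constant $\ft_\bC$-valued forms. Call such a form $a_0$ \emph{regular} if no root takes a value in $2\pi i(\bZ+\tau\bZ)$ on the corresponding $\alpha_0$.

On the Fourier mode $e^{2\pi i(kx+ly)}$ in the root space of $\rho$, the operator $V+\operatorname{ad}\alpha_0$ acts by $2\pi i(l-k\tau)+\rho(\alpha_0)$. For regular $a_0$ these numbers are bounded away from zero, apart from the constant modes in $\ft_\bC$. So every $1$-form is the sum of a direction of type (i), a direction of type (ii) at $a_0$, and a constant $\ft_\bC$-valued form.

Suppose that all derivatives of $\mathcal D$ of order at most $n$ vanish at all regular $a_0$. Differentiate (i) and (ii) $n$ times at such a point. This shows that the derivative of order $n+1$ vanishes when one of its arguments is of type (i) or (ii). It also vanishes when one argument is constant and $\ft_\bC$-valued, since we can differentiate the hypothesis in that direction. By induction all derivatives of $\mathcal D$ vanish at $a_0$. As $\mathcal D$ is entire on every complex line, $\mathcal D=0$.
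\end{proof}

Let $\Sigma$ be a family of supertori with a map to $X$. Choose an oriented basis $\gamma_1,\gamma_2$ of deck transformations and a framed horizontal loop $c$ for $\gamma_1$. In the covering of $\Sigma$ with fundamental group generated by $\gamma_1$, the loop $\gamma_2c$ is higher than $c$, and $\sE(\gamma_2c)=\sE(c)$.

\begin{cor}\label{torus}
If the character of $\sH$ is modular, then the function
\[
Z(\Sigma)=\Tr SP(\gamma_2c,c)\in\cinf(S)
\]
depends neither on $c$ nor on the basis.
\end{cor}
\begin{proof}
If $c'$ lies strictly between $c$ and $\gamma_2c$, then Theorem \ref{sp} and the cyclicity of the trace give
\[
\Tr SP(\gamma_2c,c)=\Tr\big(SP(c',c)\,SP(\gamma_2c,c')\big)=\Tr SP(\gamma_2c',c').
\]
Locally in $S$, any two loops can be compared in this way with a common third one, after translation by powers of $\gamma_2$. So the choice of $c$ does not matter.

Now take a map $\iota$ as in Lemma \ref{horizontal}, and frame it. Its slices $y=\mathrm{const}$ form a monotone path from a loop $c$ to $\gamma_2c$. By \eqref{nabla},
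\begin{equation}\label{Z}
Z(\Sigma)=\mathrm{Hol}(\sL_\iota)\cdot\exp\Big(\int\iota^*B\Big)\cdot\sZ(\tau,\iota^*\tilde A).
\end{equation}
For another basis the form $\varpi$ is only rescaled, so we can use $\iota$ composed with an element of $SL_2(\bZ)$. The first factor is unchanged by (G3), and the second is clearly unchanged. The third is unchanged by Proposition \ref{ward}. That proposition is an identity of holomorphic functions, so it persists when the arguments have nilpotent parts.
\end{proof}

\section{Field theories and elliptic cohomology}

\subsection{Main Theorem}
For a character $f$ as above, write
\[
f(\tau,P)=\sum_nq^n\ch(P\times_G\sH_n)\in H^{ev}(X;\bQ)((q)).
\]
This is obtained from $f$ by substituting the Chern roots of $P$ for $2\pi ih$.

\begin{thm}\label{main}
Let $X$ be a manifold, and let $P\to X$ be a principal $G$-bundle with a connection and a string structure of level $b$. Let $\sH$ be a real positive energy representation of level $b$ with modular character $f$. These data determine a $2|1$-dimensional Euclidean field theory $E$ over $X$ such that:
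\begin{enumerate}
\item On constant loops, $E$ is the bundle $P\times_G\sH^\infty$, and rotation of loops is generated by $L_0$.
\item $\ch(E)=f(\tau,P)$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $Y$ be a connected object. Choose the generator $\gamma$ for which the height increases from the past side of the core to the other side. Consider the framed horizontal loops in the core, regarded as a strip of width zero. They exist locally in $S$. By Theorem \ref{sp}(1) and (2), the maps $SP(c',c)$ between them are isomorphisms satisfying the cocycle condition. So the modules $\sE(c)$ glue to a sheaf $E(Y)$. It is paired symmetrically with $E(Y^\vee)$. On disjoint unions we take tensor products.

A strip with lower boundary $Y_0$ and upper boundary $Y_1$ determines a map $SP:E(Y_0)\to E(Y_1)$. This uses the boundary identifications only to infinite order along the cores. To the four types of connected bordism in Section \ref{eft} we assign
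\begin{itemize}
\item[(I)] the map $SP$;
\item[(L)] the bilinear form $v\otimes w\mapsto(SP\,v,w)$;
\item[(R)] the element of $E(Y_1)\hat\otimes E(Y_0^\vee)$ corresponding to $SP$, which exists by Theorem \ref{sp}(4);
\item[(T)] the function $Z(\Sigma)$ of Corollary \ref{torus}.
\end{itemize}
In cases (L) and (R) either end could be regarded as the lower one. The two choices agree, by Theorem \ref{sp}(3) and the symmetry of the pairing. The assignments are natural for base change and isometries, so they glue over $S$.

A component of a composite bordism that was not already closed consists of strips joined end to end. If they form a chain, contracting the corresponding tensors composes the maps $SP$. By Theorem \ref{sp}(2), the result is the value assigned to the glued strip. If they form a cycle, contraction gives the trace of the composite. By Corollary \ref{torus}, this is the value assigned to the glued torus. Identity bordisms go to identities, by Theorem \ref{sp}(2).

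The flip commutes with every map of supermanifolds, so it preserves each framed loop. It therefore acts on $\sE(c)$ through the parity automorphism of $S$. This is the grading involution, because $\sH$ is purely even. So $E$ is a field theory.

For constant maps to $X$ we have $\mu=0$ and $B=0$, and we can use frames independent of $x$. Then $\sL$ is trivial and $a_x=0$. So \eqref{nabla} reduces to the action of $\fg$ on $\sH^\infty$ together with the term in $L_0$. This proves (1). We prove (2) in the next subsection.
\end{proof}

\subsection{Recovering the character}
Consider the family $\Pi TX\times\rdu/(\bZ+\tau\bZ)$ of Section \ref{eft}. In \eqref{Z} take
\[
\iota(x,y)=(x+\tau y,\ x+\bar\tau y,\ 0),
\]
framed by a local section of $P$ over $X$. The resulting map to $P$ does not depend on $(x,y)$. So the holonomy of $\sL$ is $1$, and $\iota^*A=0$. The form $H+T$ of Lemma \ref{B} does not involve $dz$. By the proof of Lemma \ref{three}, $\beta$ is then a multiple of $\omega\,d\theta$. Hence $\iota^*B=0$.

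Regard forms on $X$ as functions on $\Pi TX$. In the chosen trivialization $\nabla_D=D+A+\theta\,dA$, so $\nabla_D^2=\partial_{\bar z}+F$ at $\theta=0$. Therefore $\iota^*\tilde A=F\,(dx+\bar\tau dy)$ and $\alpha=(\bar\tau-\tau)F$. We obtain
\[
Z_\tau=e^{(\tau-\bar\tau)\la F,F\rb}\,\Tr\big(q^{L_0}e^{(\tau-\bar\tau)J(F)}\big).
\]
The first factor is cohomologous to $1$, since $\la F,F\rb=dH$. Dividing the part of degree $2j$ by $(4\pi\im\tau)^j$ turns the second factor into $\Tr(q^{L_0}e^{iJ(F)/2\pi})$, which represents $f(\tau,P)$. This proves Theorem \ref{main}(2).

\subsection{Jacobi forms}
From now on $G$ is a product, possibly empty, of groups $SU(n)$ and $Spin(2n)$ with $n\geq2$, and the level is one. Let $Q\subset i\ft$ be the coroot lattice, $l$ its rank, and $Q^*$ its dual with respect to $b$.

A \emph{Jacobi form of weight $k$} is a holomorphic function $f$ on $\bH\times\ft_\bC$, with an expansion in $\bC[Q^*]((q))$, such that
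\begin{gather*}
f(\tau,h+\tau\nu)=e^{-\pi i\tau b(\nu,\nu)-2\pi i\,b(\nu,h)}f(\tau,h)\qquad(\nu\in Q),\\
f(-1/\tau,h/\tau)=\tau^ke^{\pi i\,b(h,h)/\tau}f(\tau,h).
\end{gather*}
It is \emph{integral} if the expansion lies in $\bZ[Q^*]((q))$.

The irreducible representations of level one are indexed by $\lambda\in Q^*/Q$. Up to powers of $q$, their characters are
\[
\chi_\lambda=\eta(\tau)^{-l}\sum_{\nu\in\lambda+Q}q^{b(\nu,\nu)/2}e^{2\pi i\,b(\nu,h)} .
\]
Apart from the exponential factor in \eqref{jacobi}, they transform by a unitary representation of $SL_2(\bZ)$ \cite[Chapters 12, 13]{Ka}.

The first law above says that $f=\sum_\lambda f_\lambda(\tau)\chi_\lambda$. If $f$ is integral, each $f_\lambda$ is a fractional power of $q$ times an element of $\bZ((q))$. So $f$ is a virtual character, and $f(\tau,P)$ is defined. If all coefficients of the $f_\lambda$ are nonnegative, then $f$ is the character of a positive energy representation.

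\begin{prop}\label{virtual}
Let $f$ be an integral Jacobi form of weight zero, and let $P\to X$ be a $G$-bundle with $p(P)=0$. Then $2f(\tau,P)$ is the Chern character of a field theory over $X$. If $G=Spin(8n)$, so is $f(\tau,P)$.
\end{prop}

\begin{proof}
We write $f$ as a difference of two modular characters.

The function $\sum|f_\lambda|^2$ is $SL_2(\bZ)$-invariant, and is $O(e^{C\im\tau})$ on the standard fundamental domain. So it is $O(e^{C/\im\tau})$ for $\im\tau\leq1$. Cauchy's estimate at $\im\tau=n^{-1/2}$ shows that the $n$-th coefficient of $f_\lambda$ is $O(e^{C'\sqrt n})$.

Embed $Q$ primitively in an even unimodular lattice $\Gamma$ of rank $24s$. This is possible because $A_{n-1}$ and $D_n$ are primitive in $D^+_{24s}$ when $24s>n$, and we can take direct sums. The theta function of $\Gamma$, divided by $\eta^{24s}$ and restricted to $\ft_\bC$, is an integral Jacobi form $g$ of weight zero. Each $g_\lambda$ is the theta series of a coset of $Q^\perp$, divided by $\eta^{24s-l}$. All $\lambda$ occur, since $\Gamma\to Q^*$ is onto. So each $g_\lambda$ is nonzero and has nonnegative coefficients.

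Let $j=q^{-1}+744+\cdots$ be the modular invariant. The coefficients of $qj$ are at least the partition numbers $\mathrm p(n)$, and $\mathrm p(n)\geq e^{c\sqrt n}$ for some $c>0$ and all $n\geq2$. So the coefficient of $q^{n-M}$ in $j^M$ is at least $\mathrm p(\lfloor n/M\rfloor)^M$. This is at least $c_Me^{c\sqrt{Mn}}$ for all $n\geq0$, with $c_M>0$. Choose $M$ large, and then an integer $K$ large. Then all coefficients of the series $Kj^Mg_\lambda+f_\lambda$ are nonnegative. Thus $Kj^Mg+f$ and $Kj^Mg$ are modular characters of representations $\sH^+$ and $\sH^-$.

Choose a connection and a string structure on $P$. Apply Theorem \ref{main} to the real representations $\sH^\pm\oplus\bar\sH^\pm$. Their characters are twice those of $\sH^\pm$, because \eqref{jacobi} implies that a modular character is even in $h$. The difference of the two Chern characters is $2f(\tau,P)$. By Section \ref{eft} it is again the Chern character of a field theory.

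For $Spin(8n)$, the lowest energy spaces at level one are the trivial, vector and half-spin representations. These are real, so no doubling is needed.
\end{proof}

To produce Jacobi forms we use the function
\[
\vartheta(\tau,w)=(e^{w/2}-e^{-w/2})\prod_{n\geq1}\frac{(1-q^ne^w)(1-q^ne^{-w})}{(1-q^n)^2}=w+O(w^3).
\]
It satisfies
\begin{equation}\label{theta}
\begin{split}
\vartheta(\tau,w+2\pi i\tau)&=-q^{-1/2}e^{-w}\vartheta(\tau,w),\\
\vartheta(-1/\tau,w/\tau)&=\tau^{-1}e^{w^2/4\pi i\tau}\vartheta(\tau,w).
\end{split}
\end{equation}
For $SU(n)$ write $2\pi ih=(w_1,\dots,w_n)$, with $\sum w_i=0$. Let $e_k$ be the elementary symmetric functions of the $w_i$. The forms in the next lemma are due to Wirthm\"uller \cite{Wi}, and the generating function is that of \cite{Be}.

\begin{lem}\label{weak}
For $k=0$ and $2\leq k\leq n$ there are Jacobi forms $\varphi_k$ for $SU(n)$, of weight $-k$, with
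\[
\varphi_k=e_k+(\text{terms of degree}>k\text{ in }h).
\]
There is an integer $r=r(n)$ such that all the forms $6^r\varphi_k$ are integral.
\end{lem}
\begin{proof}
By \eqref{theta}, $\Psi(w)=\prod_i\vartheta(\tau,w+w_i)/\vartheta(\tau,w)$ is elliptic for the lattice $2\pi i(\bZ+\tau\bZ)$. Its only pole is at $0$, and has order at most $n$. So $\Psi=\sum_k\varphi_k\,\wp_k(w)$, where $\wp_k=w^{-k}+\cdots$ is the monomial in $\wp$ and $-\wp'/2$ of degree at most one in the latter. Since $\wp_k$ has weight $k$, the transformation laws of $\varphi_k$ follow from \eqref{theta}.

Each quotient $\partial_w^m\vartheta/\vartheta$ has at most a simple pole at $0$, with residue $1$ for $m=1$. So the term of degree $m$ in the Taylor expansion of $\Psi$ in $h$ has a pole of order at most $m$, and its coefficient of $w^{-m}$ is $e_m$. This gives the leading term of $\varphi_k$.

Finally, expand in $u=e^w-1$. Then $\Psi$ has coefficients in $\bZ[Q^*][[q]]$. From
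\[
\wp=\frac1{12}+\frac{e^w}{(e^w-1)^2}+\sum_{m\geq1}\sum_{t|m}t\,(e^{tw}-2+e^{-tw})\,q^m
\]
we see that $12\wp$ and $\wp'$ have coefficients in $\bZ[[q]]$. Since $\wp_k=u^{-k}+\cdots$, the $\varphi_k$ are found from a finite unitriangular system whose denominators are powers of $2$ and $3$.
\end{proof}

\subsection{Realizing elliptic cohomology classes}
Let $X$ be a closed manifold. Write $\MF_j$ for the weakly holomorphic modular forms of weight $j$ with integer coefficients. It is zero for odd $j$. Let $M(X)$ be the group of Laurent series $\sum_nq^n\ch(V_n)$, with $V_n\in K^0(X)$, whose component of degree $2j$ lies in $H^{2j}(X;\bQ)\otimes\MF_j$ for each $j$.

Evaluation at the Tate curve gives a map $\TMF\to K((q))$, which on coefficients is $q$-expansion (see \cite{HL}). Composing with the usual Chern character, we obtain
\[
\ch:\TMF^0(X)\to M(X).
\]
This map is a rational isomorphism onto $\bigoplus_jH^{2j}(X;\bQ)\otimes\MF_j$.

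The classes $f(\tau,P)$ of Proposition \ref{virtual} also lie in $M(X)$. Indeed, by \eqref{jacobi}, the Taylor term of $f$ of degree $j$ in $h$ has weight $j$ modulo multiples of $b(h,h)$. Substituting Chern roots turns $b(h,h)$ into a multiple of $p(P)=0$.

\begin{thm}\label{realize}
For each $d$ there is a positive integer $N_d$, with no prime factor greater than $\max(3,d/2)$, such that the following holds. For every closed $d$-manifold $X$ and every $\xi\in M(X)$, the class $N_d\,\xi$ is the Chern character of a $2|1$-dimensional Euclidean field theory over $X$. In particular this applies to the Chern character of every element of $\TMF^0(X)$.
\end{thm}

\begin{proof}
We may assume that $X$ is connected. Put $n_0=2$ and $n_m=4\cdot6^{2r(d)}(2m-1)!$ for $1\leq m\leq d/4$. Suppose that $\xi\in M(X)$ vanishes in degrees below $4m$. We shall find a field theory whose Chern character lies in $M(X)$ and agrees with $n_m\xi$ in degrees at most $4m$. The components in degrees $4m+2$ always vanish. So the theorem follows by subtracting and repeating, with $N_d=\prod_mn_m$.

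For $m=0$, apply Proposition \ref{virtual} to the trivial group.

Let $m\geq1$. The coefficients $V_n$ of $\xi$ lie in the subgroup of $K^0(X)$ on which $\ch_j$ vanishes for all $j<2m$. The image of this subgroup under $\ch_{2m}$ is a finitely generated subgroup of $H^{4m}(X;\bQ)$. Choosing a basis for it, we write the component of $\xi$ in degree $4m$ as a finite sum of terms $g\cdot\ch_{2m}(W)$, with $W$ in the subgroup and $g\in\MF_{2m}$. It suffices to treat one such term.

By stability there are complex vector bundles $V,V'$ of rank $d$ with
\[
[V]=d+W+W^*,\qquad [V']=d-W-W^* .
\]
Their first Chern classes vanish, so together they come from a bundle $P$ with structure group $SU(d)\times SU(d)$. We have $p(P)=-c_2(V\oplus V')=0$. By Lemma \ref{weak},
\[
f(\tau,h,h')=-6^{2r(d)}\,g(\tau)\,\varphi_{2m}(\tau,h)\,\varphi_0(\tau,h')
\]
is an integral Jacobi form of weight zero for this group. By Proposition \ref{virtual}, $2f(\tau,P)$ is the Chern character of a field theory. It vanishes in degrees below $4m$, and its component in degree $4m$ is $-2\cdot6^{2r(d)}g\cdot c_{2m}(V)$.

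Since $\ch_j(V)=0$ for $0<j<2m$, Newton's identities give
\[
c_{2m}(V)=-(2m-1)!\,\ch_{2m}(V)=-2\,(2m-1)!\,\ch_{2m}(W)
\]
in rational cohomology. So that component is $n_m\,g\cdot\ch_{2m}(W)$, as required.
\end{proof}

\subsection{An example}
We finish with the elliptic Euler class. Let $V$ be a real spin vector bundle of rank $8n$ over $X$ with $\frac12p_1(V)=0$, and let $\pm w_1,\dots,\pm w_{4n}$ be its Chern roots. Let $g\in\MF_{4n}$. By \eqref{theta},
\[
f=g(\tau)\prod_{i=1}^{4n}\vartheta(\tau,w_i)
\]
is an integral Jacobi form of weight zero for $Spin(8n)$. The signs in \eqref{theta} cancel, because vectors of the lattice $D_{4n}$ have even coordinate sum.

By Proposition \ref{virtual}, there is a field theory over $X$ whose Chern character is $g$ times the elliptic Euler class $\prod_i\vartheta(\tau,w_i)$ of $V$. When the rank is $24s$ we can take $g=\Delta^s$, a power of the discriminant. Then $f$ is the periodic partition function of the free fermions in $V$.

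\begin{cor}\label{sphere}
There is a $2|1$-dimensional Euclidean field theory over $S^{24}$ with Chern character $2\Delta\cdot[S^{24}]$, where $[S^{24}]$ generates $H^{24}(S^{24};\bZ)$. No element of $\TMF^0(S^{24})$ has this Chern character. Consequently, there is no map from the field theories of \cite{ST2} over $S^{24}$ to $\TMF^0(S^{24})$ that is compatible with Chern characters.
\end{cor}
\begin{proof}
Take $V=TS^{24}$ and $g=\Delta$. The product $\prod_i\vartheta(\tau,w_i)$ is the Euler class of $V$ plus terms of higher degree, so it equals $2[S^{24}]$.

The component of degree $24$ of the Chern character of a class in $\TMF^0(S^{24})$ is $[S^{24}]$ times an element of the image of $\pi_{24}\TMF\to\MF_{12}$. A multiple $k\Delta$ lies in this image only if $24$ divides $k$ (\cite[Proposition 4.6]{Ho}; see \cite{BR} for a proof).
\end{proof}

Over a point this discrepancy cannot be seen in degree zero, since $\pi_0\TMF$ maps onto $\MF_0$. If the conjecture of Stolz and Teichner holds compatibly with Chern characters, the theory of Corollary \ref{sphere} has no local refinement of degree zero.

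\end{document}
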